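# Linear response and conditional mixing for Lozi maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the SRB measure of the Lozi map is differentiable in the parameters at almost every point of the Misiurewicz region, with derivative given by Ruelle's formula. Averages of $C^1$ observables lie in $W^{1,p}_{\rm loc}$ for every $p<\infty$. This answers a question of Wormell and contrasts with the tent-map limit, where linear response fails. The main step is a proof of her conditional mixing conjecture for Lozi maps, with an exponential rate and including the singular line.

## 1. Introduction

Consider the Lozi maps
$$f_\theta(x,y)=(1+y-a|x|,\;bx),\qquad \theta=(a,b)\in\mathcal M=\{b>0,\ a\sqrt2>b+2,\ 2a+b<4\}.$$
Each has a unique SRB measure $\rho_\theta$ on its attractor [M, Y]. Observables and their norms are taken on $[-2,2]^2$, which contains the attractor. Put $R_A(\theta)=\rho_\theta(A)=\int A\,d\rho_\theta$.

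*Linear response* means that $R_A$ is differentiable and satisfies Ruelle's formula
$$\partial_vR_A(\theta)=\sum_{n\ge0}\kappa_n(\theta;A,X_v),\qquad \kappa_n(\theta;A,X)=\int\nabla(A\circ f_\theta^n)\cdot X\,d\rho_\theta. \tag{1}$$
Here $v\in\{a,b\}$ and $X_v=\partial_vf_\theta\circ f_\theta^{-1}$, so $X_a=(-|y|/b,0)$ and $X_b=(0,y/b)$. More generally, we consider continuous vector fields $X$ that are $C^2$ on each half-plane $\pm y\ge0$. We write $\|X\|$ for the larger of the two $C^2$ norms.

The *slice* of $\rho_\theta$ on the line $x=\zeta$ is the measure
$$\rho_{\theta,\zeta}(B)=\lim_{\delta\to0}\frac1{2\delta}\int_{|x-\zeta|<\delta}B\,d\rho_\theta .$$
It exists for every $\zeta$ [W2, Theorem 2.1]. *Conditional mixing* [W1] means that its iterates, with any smooth weight, converge to the corresponding multiple of $\rho_\theta$.

### Previous results

Linear response holds for Axiom A attractors [R1] and for some partially hyperbolic systems [D]. It typically fails for tent maps, the case $b=0$. For transversal families and observables of positive asymptotic variance, $R_A$ is not Lipschitz on any set of positive measure [dLS]; see also [BS]. Ruelle [R2] argued heuristically that the transverse fractal structure of an attractor can restore differentiability.

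For Lozi maps, the best known regularity was Hölder continuity with any exponent below one ([DL]; see the discussion in [W2]). Wormell asked whether they have linear response [W2]. She proved that the $\kappa_n$ decay exponentially, assuming a conjectural form of conditional mixing on the singular line $x=0$. Even under that assumption, differentiability was supported only numerically.

In [W1] she proved conditional mixing for certain baker's maps. She conjectured it for generic Lozi parameters and almost every $\zeta$ [W1, Conjecture 4.1].

Recent positive results for systems with singularities concern interval maps with cusps [BG], or perturbations of a system with a smooth invariant measure [C1, C2]. The dissipative case is singled out as an obstacle in [C2].

### New results

**Theorem A.** *There is a set $\mathcal M'\subset\mathcal M$ of full Lebesgue measure such that the following hold.*

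1. *For each $\theta\in\mathcal M'$ there are $C,c>0$ with $|\kappa_n(\theta;A,X)|\le Ce^{-cn}\|A\|_{C^1}\|X\|$ for all $n,A,X$.*
2. *For every $A\in C^1$, the function $R_A$ is differentiable at every $\theta\in\mathcal M'$, and (1) holds there.*
3. *For every $A\in C^1$ and $p<\infty$, we have $R_A\in W^{1,p}_{\rm loc}(\mathcal M)$.*

**Theorem B.** *Fix any $\zeta\in\mathbb R$. For almost every $\theta\in\mathcal M$ there are $C,c>0$ such that, for all $n$ and all Lipschitz $A,B$,*
$$\big|\rho_{\theta,\zeta}(B\cdot A\circ f_\theta^n)-\rho_\theta(A)\,\rho_{\theta,\zeta}(B)\big|\le Ce^{-cn}\|A\|_{\rm Lip}\|B\|_{\rm Lip}.$$

By Fubini's theorem, this proves Conjecture 4.1 of [W1] on $\mathcal M$, with "generic" meaning almost every. We make no claim about any individual parameter, or about the Anosov conjecture in [W1].

### Method

We estimate a second moment in $\theta$. Take one point of the slice and move $\theta$ along a curve on which its itinerary stays fixed. We show that the orbits of most other points of the slice equidistribute along this curve.

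The obstruction would be that many points nearly keep their itineraries along the same curve. This would force a product of a past contraction rate and a future expansion rate to be nearly constant on it. We show that the level curves of such products continue analytically to $a=\infty$, where no bounded orbit meets the line $x=\zeta$. That gives the contradiction.

Several tools are adapted from earlier work. Parameter second moments are standard in projection theory [PS], and Fu [F] used them for the response of Bernoulli convolutions. Comparing parameter and phase derivatives follows [BC, S]. Our matching functions are versions of Ishii's pruning functions [I]. Growth lemmas and coupling are classical [CM]; we prove the uniform versions needed here.

## 2. Preliminaries

The theorems are local, so fix a small closed square $Q_0\subset\mathcal M$ with centre $(a_*,b_*)$. Constants $C,c>0$ may change from line to line. They are uniform in $\theta\in Q_0$ and in all words, curves and times, but may depend on auxiliary constants already fixed. Lebesgue measure is written $|\cdot|$, and $\mathcal S=\{x=0\}$.

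On $\mathcal M$ we have $\sqrt2<a<2$ and $b<1/2$. Put $s_0=b_*/\sqrt2<0.4$. After shrinking $Q_0$, choose $\lambda>\sqrt2$ with $a-s_0\ge\lambda$ and $b/\lambda<s_0$ on $Q_0$. Set
$$\Lambda=2.4,\qquad \vartheta=\sqrt2/\lambda<1,\qquad \eta_0=1/10.$$
On bounded sets, $f_\theta^n(p)$ is $C^n$-Lipschitz in $(\theta,p)$.

### 2.1 Geometry

The fixed point $(x_*,bx_*)$, where $x_*=1/(1+a-b)\in(1/3,1)$, has eigenvalues $-\alpha$ and $\beta$. They satisfy $a=\alpha-\beta$, $b=\alpha\beta$, $\sqrt2<\alpha<2$ and $0<\beta<1/4$. Put $\alpha'=\alpha-2\beta$. Misiurewicz's triangle $\Delta=\Delta_\theta$ has vertices
$$v_0=\frac{(1,0)}{1-\beta},\quad v_1=fv_0=\frac{(1-\alpha,\,b)}{1-\beta},\quad v_2=fv_1=\frac{(1-(\alpha-1)\alpha',\;b(1-\alpha))}{1-\beta}.$$
It lies in $[-2,2]^2$, and $v_0v_1$ is the unstable line of the fixed point.

We have $f\Delta\subset\Delta$ [M]. To check this on all of $\mathcal M$, note that the first coordinate of $f$ is the minimum of those of its affine branches $f_\pm$. These branches send the half-plane below $v_0v_1$ to the left of the lines $v_0v_1$ and $v_0v_2$, respectively. By concavity, it remains to see that $f_\pm(v_2)$ lie to the right of the line $v_1v_2$. Their horizontal displacements from it, multiplied by $1-\beta$, are
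$$(\alpha-1)\Big[\alpha'(a-1)-\alpha\beta+\tfrac{(\alpha-1)\alpha'^2}{\alpha}\Big],\qquad (2-\alpha)\Big[\tfrac{\alpha(1+\alpha)}2+\alpha'-\tfrac{(\alpha-1)\alpha'^2}{2\alpha}\Big].$$
Both are positive.

Since $b\alpha<1$, we have $y>-\alpha/(1+\alpha)>-2/3$ on $\Delta$. The stable line of the fixed point is $y=\alpha x-\alpha/(1+\alpha)$. Two facts follow.

* **(G1)** An orbit $(x_j,y_j)$ in $\Delta$ never has $|x_j|\le\eta_0$ at two consecutive times.
* **(G2)** A segment from $f(\Delta\cap\mathcal S)$ to $\Delta\cap\mathcal S$ crosses the stable line in $x>0$, at distance at least $c$ from its ends.

A *u-segment* is a segment $W\subset\Delta$ on a line $y=P+sx$ with $|s|\le s_0$. We identify $W$ with the measure $dx$ on it, and write $|W|$ for its mass. The branch with sign $\sigma$ stretches $x$-length by $|s-a\sigma|\in[\lambda,\Lambda]$, and acts on lines by
$$s'=b/(s-a\sigma),\qquad P'=-s'(1+P). \tag{2}$$
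So slopes remain at most $b/\lambda<s_0$ in modulus. Along a common itinerary of length $j$, differences of slopes contract by $4^{-j}$, and differences of the pairs $(P,s)$ contract by $C2^{-j}$.

### 2.2 A growth lemma

The following definition covers curves in both phase space and parameter space.

Let $x_j:I\to[-2,2]$, $j\ge0$, be continuous functions on an interval, satisfying (G1) at every point. Let $\mathcal P_j$ be the partition of $I$ by the zeros of $x_0,\dots,x_{j-1}$. We call $(x_j)$ a *chain* if there are numbers $\Lambda_J>0$, for $j\ge 0$ and $J\in\mathcal P_j$, such that:

* $x_j$ is $C^1$ on $J$, with $\Lambda_J/2\le|x_j'|\le2\Lambda_J$;
* $\Lambda_{J'}\ge\lambda\Lambda_J$ whenever $J'\in\mathcal P_{j+1}$ lies in $J$.

Put $Z_j=\sum_{J\in\mathcal P_j}\Lambda_J^{-1}$.

**Lemma 1.** *(a) Every chain satisfies $Z_j\le C(\vartheta^jZ_0+|I|)$ and $|\{|x_j|<\delta\}|\le4\delta Z_j$.*

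*(b) For every $\varepsilon\in(0,1)$ there are $\eta,c,C>0$ such that, if $\vartheta^{\varepsilon T/2}Z_0\le|I|$, then*
$$\big|\{t:\#\{j\le T:|x_j(t)|<\eta\}\ge\varepsilon T\}\big|\le Ce^{-cT}|I|.$$

*Proof.* (a) If $J\in\mathcal P_j$ contains more than two elements of $\mathcal P_{j+2}$, then both $x_j$ and $x_{j+1}$ have zeros in $J$. By (G1), $2\Lambda_J|J|\ge\eta_0$. Hence $Z_{j+2}\le\vartheta^2Z_j+C|I|$. Together with $Z_{j+1}\le2Z_j$, this gives the first bound. The second follows from the derivative bound.

(b) Use normalized Lebesgue measure as a probability. Set $V_j=1+(\Lambda_J|J|)^{-1}$ on $J\in\mathcal P_j$. By (a),
$$\mathbb E(V_{j+i}\mid\mathcal P_j)\le C(\vartheta^iV_j+1),\qquad \mathbb P(|x_{j+i}|<2\eta\mid\mathcal P_j)\le C\eta V_j.$$
Take $L$ large and $\eta=L^{-2}$. Let $B_j$ be the union of the elements of $\mathcal P_{j+2L}$ that meet $\{|x_i|<\eta\}$ for some $j\le i<j+L$. On such an element, $x_i$ oscillates by at most $16\lambda^{-L}\le\eta$. Thus $\mathbb P(B_j\mid\mathcal P_j)\le\min(1,CV_j/L)$.

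For $H>1$ and $L\ge L(H)$, Cauchy–Schwarz gives
$$\mathbb E\big(H^{1_{B_j}}V_{j+2L}^{1/2}\mid\mathcal P_j\big)^2\le C(\vartheta^{2L}V_j+1)\big(1+H^2\min(1,CV_j/L)\big)\le C_0^2V_j,$$
where $C_0$ is independent of $H$.

Iterate this $m=\lceil T/2L\rceil$ times, starting at $j_1=\lceil\varepsilon T/2\rceil$, and again starting at $j_1+L$. At both starting times $\mathbb EV\le C$. So the number $N$ of events $B_j$ that occur in either progression satisfies $\mathbb EH^N\le CC_0^m$. On the set in (b), one of the two progressions has $N\ge\varepsilon m/2-1$. Choose $H^{\varepsilon/2}=eC_0$ and apply Markov's inequality. ∎

A *family* is a finite sum $\mu=\sum d_WW$ of u-segments, called its *pieces*, with densities $d_W>0$. Cutting along $\mathcal S$ makes $f_*\mu$ a family. Write $|\mu|$ for the mass, and put
$$Z(\mu)=\sum d_W,\qquad Y(\mu)=\sum d_W|W|^{1/2}.$$
Applying Lemma 1(a) and Cauchy–Schwarz to each piece gives
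$$Z(f_*^n\mu)\le C(\vartheta^nZ(\mu)+|\mu|),\qquad Y(f_*^n\mu)\le C_1(\vartheta^{n/2}Y(\mu)+|\mu|). \tag{3}$$

### 2.3 Uniform mixing

Let $\|h\|_{BV}=\sup|h|+\operatorname{Var}h$.

**Lemma 2.** *For every u-segment $W$ and every function $h$ of bounded variation on it,*
$$\Big|\int_Wh\,(A\circ f^n-\rho_\theta(A))\,dx\Big|\le Ce^{-cn}\|h\|_{BV}\|A\|_{\rm Lip}.$$
*Moreover, $|\rho_\theta(A)-\rho_{\theta'}(A)|\le C|\theta-\theta'|^c\|A\|_{\rm Lip}$.*

*Proof.* Call a family *proper* if it has mass one and $Y\le Y_0=\max(4,8C_1)$. Let $E_n$ be the supremum of $|(\mu-\mu')(A\circ f^n)|$ over proper $\mu,\mu'$ and $\|A\|_{\rm Lip}\le1$. Let $W_*$ be the part of $v_0v_1$ over $I_*=[x_*/2,3x_*/2]$.

Any two families of equal mass with $Y\le y$ satisfy
$$|(\mu-\mu')(A\circ f^n)|\le2yE_n. \tag{4}$$
Indeed, add to both the multiple of $W_*$ that brings the mass to $2y$, and normalize.

*Nearby segments.* Let $W$ lie over $I_*$, with coefficients $(P,s)$ within $\varepsilon$ of those of $W_*$. Iterate the pair. At each step, cut both segments at $x=0$ and apply $f$. From each pair of images, keep the part over the common $x$-interval, with the smaller of the two densities.

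By (3), the densities of the kept pairs have bounded sum. By (2), at step $j$ the endpoints and the relative densities differ by $O(\varepsilon2^{-j})$. So the two families discarded at step $j$ have equal mass and $Y\le C(\varepsilon2^{-j})^{1/2}$. By (4),
$$|(W-W_*)(A\circ f^n)|\le C'\varepsilon^{1/2}\Big(2^{-n}+\sum_{j=1}^n2^{-j/2}E_{n-j}\Big). \tag{5}$$
Fix $\varepsilon$ with $C'\varepsilon^{1/2}\le1/36$.

*Reaching $W_*$.* This step is Misiurewicz's argument. Suppose $|W|\ge(2Y_0)^{-2}$. If $f_*^2W$ has at most two pieces, one of them has length at least $\vartheta^{-2}|W|$, and we continue with that piece. After boundedly many steps, we reach a segment that is cut and has an image piece that is cut again.

Now (G2) applies. The crossing point converges to the fixed point while staying away from $\mathcal S$. Hence, for every sufficiently large $N$, uniformly in $W$, the image $f^NW$ contains a segment to which (5) applies.

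*Coupling.* A proper family has at least half its mass on pieces of length at least $(2Y_0)^{-2}$. Its $N$-th image therefore contains segments as in (5) with total density $d=\Lambda^{-N}/8$. Removing them multiplies $Y$ by at most $\sqrt3$. By (3), the normalized remainder is proper if $N$ is large. Thus
$$E_{n+N}\le(1-d/3)E_n+\frac d{18}\Big(2^{-n}+\sum_{j=1}^n2^{-j/2}E_{n-j}\Big).$$
The coefficients of the $E_i$ on the right sum to at most $1-d/6$. Induction gives $E_n\le Ce^{-cn}$.

Applying (4) to $\mu$ and $f_*\mu$ shows that all normalized families converge exponentially to one limit. The SRB measure is invariant and is an average of absolutely continuous measures on u-segments, so it equals this limit.

The first claim follows from (4) when $h$ is the indicator of an interval, and then in general by integration by parts. For the second, iterate a common segment $c\log(1/|\theta-\theta'|)$ times under both maps. ∎

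### 2.4 Matching functions

Let $\Omega=\{(a,b)\in\mathbb C^2:|a|>1+|b|\}$, and fix an open complex ball $\mathcal U$ with $Q_0\subset\mathcal U\Subset\Omega$. For a word $\sigma=(\sigma_l)_{i<l<j}$ of signs, with $j\le\infty$, consider
$$x_{l+1}+a\sigma_lx_l-bx_{l-1}=1\qquad(i<l<j). \tag{6}$$
Prescribe $bx_i$, and also $x_j$ if $j<\infty$. By the contraction principle, for $\theta\in\Omega$ there is a unique bounded solution, and
$$|x_l|\le\frac{1+|bx_i|+|x_j|}{|a|-1-|b|},$$
with $x_j$ omitted if $j=\infty$. The solution is holomorphic in $\theta$. It is uniformly Lipschitz in $\theta\in Q_0$ and in bounded boundary data. For real parameters it is an orbit segment whenever all $\sigma_lx_l\ge0$.

For a finite word of length $|\sigma|$, let $D_\sigma$ be the value at $j$ of the homogeneous solution with values $0,1$ at $i,i+1$. Its modulus is the stretching factor of a horizontal segment. On $Q_0$,
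$$\lambda^{|\sigma|}\le|D_\sigma|\le\Lambda^{|\sigma|},\qquad |\nabla\log|D_\sigma||\le C|\sigma|. \tag{7}$$

Let $\bar y,\zeta,h\in[-2,2]$. A *past* is a word $\omega=(\sigma_{-k},\dots,\sigma_{-1})$; we solve (6) for it with $bx_{-k-1}=\bar y$ and $x_0=\zeta$. A *future* is a word $\sigma=(\sigma_1,\sigma_2,\dots)$; we solve (6) for it with $x_0=\zeta$, and with $x_{n+1}=h$ if it has finite length $n$. An empty word is allowed when its end datum is zero. The associated *matching function* is
$$K(\theta)=1-a|\zeta|+bx_{-1}(\theta)-x_1(\theta).$$
It vanishes when the two solutions fit together at time $0$. On $\Omega$ it satisfies
$$\big|K-1+a|\zeta|\big|\le\frac{7(1+|b|)}{|a|-1-|b|}. \tag{8}$$
Let $\mathcal K$ be the set of all holomorphic functions on $\Omega$ that are real at real points and satisfy (8) for some $\zeta\in[-2,2]$. It is compact. By (8):

* **(K)** No $K\in\mathcal K$ vanishes identically on a real curve along which $a\to+\infty$ and $b$ stays bounded.

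We need three identities. Each follows by subtracting two solutions of (6).

First, continue the past solution forward with the symbols $\sigma_0=\operatorname{sign}\zeta$ and $\sigma=(\sigma_1,\dots,\sigma_n)$. The resulting value $\tilde x_{n+1}$ satisfies
$$\tilde x_{n+1}-h=D_\sigma K. \tag{9}$$

Second, if two infinite futures first differ at time $j$, then
$$x_1-x_1'=w/D_+,\qquad w=x_j-x_j', \tag{10}$$
where $D_+$ belongs to their common word of length $j-1$. The same calculation shows that two matching functions with the same past and the same first $n\ge1$ future symbols satisfy
$$\|K-K'\|_{C^1(Q_0)}\le Cn\lambda^{-n}. \tag{11}$$

Third, if two pasts, read backwards, first differ at time $-l$, then
$$b(x_{-1}-x_{-1}')=\pm b^lu/D_-,\qquad u=x_{-l}-x'_{-l}, \tag{12}$$
where $D_-$ belongs to their common word of length $l-1$. Here we used that the Wronskian of two homogeneous solutions is multiplied by $-b$ at each step.

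For actual orbits, opposite symbols give $|u|=|x_{-l}|+|x'_{-l}|$ and $|w|=|x_j|+|x'_j|$.

**Lemma 3.** *Let $\psi$ be holomorphic and bounded by a fixed constant on a fixed disc about $0$, and real on the real axis. Let $M\ge1$ be an integer, let $r$ be small, and put $S=\sup_{[0,r]}|\psi|$.*

*(a) If $S\le r^M$, then $|\psi^{(j)}|\le C_jr$ on $[0,r]$ for every $j<M$.*

*(b) If $S\ge r^M$, then $|\{t\in[0,r]:|\psi(t)|\le r^{1/2}S\}|\le C_Mr^{1+1/(2M)}$.*

*(c) There is $M_0$ such that every $K\in\mathcal K$ has $\sup|K|\ge r^{M_0}$ on every horizontal segment in $Q_0$ of small length $r$. Also, $|\{\theta\in Q_0:|K|<\delta\}|\le C\delta^c$.*

*Proof.* For (a), the Taylor polynomial of degree $j$ is $O(r^{j+1})$ on $[0,r]$. So its top coefficient is $O(r)$.

For (b), the Taylor polynomial $P$ of degree $M$ approximates $\psi$ within $C_MrS$. Apply the Remez inequality $|\{t\in[0,r]:|P|\le\varepsilon\sup_{[0,r]}|P|\}|\le4\varepsilon^{1/M}r$.

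If the first claim of (c) failed, (a) and compactness would give some $K\in\mathcal K$ vanishing on a horizontal ray. This contradicts (K). The second claim follows from (b) with $\delta=r^{M_0+1/2}$. ∎

### 2.5 Approximate slices

Fix an open square $U$ contained in $\Delta_\theta$ for all $\theta\in Q_0$. Let $W_0=I_0\times\{\bar y\}$ be an open horizontal segment in $U$, and put $\mu_k=f_*^kW_0$. Constants below are uniform in $W_0$ and in $\zeta\in[-2,2]$; all other slices vanish.

A past $\omega$ of length $k$ is *admissible* at $\theta$ if $x_{-k}\in I_0$ and all $\sigma_lx_l>0$. Then a piece of $\mu_k$ crosses $x=\zeta$ at $p_\omega=(\zeta,bx_{-1})$, with density $d_\omega=1/|D_\omega|$. Define
$$\nu^k=\sum_{\omega\text{ admissible}}d_\omega\,\delta_{p_\omega}.$$
Its mass is at most $Z(\mu_k)\le C$.

Call an admissible past *$\delta$-robust* if $|x_{-j}|\ge\delta$ for $1\le j\le k$ and $\operatorname{dist}(x_{-k},\partial I_0)\ge\delta$. A $C\delta$-robust past stays admissible when $(\theta,\zeta)$ moves by $\delta$.

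**Lemma 4.** *(a) Let $N\le k$, and let $E$ be a set of atoms of $\nu^k$. Suppose that $|u|\le\eta_0$ whenever two of their pasts first differ at $-l$ with $l_0\le l\le N$. Then $\nu^k(E)\le C2^{l_0}\vartheta^N$.*

*(b) An interval of length $\delta$ has $\nu^k$-mass at most $C(\delta^c+\vartheta^k)$.*

*(c) The atoms that are not $\delta$-robust have mass at most $Ck(\delta^c+e^{-ck})$.*

*(d) $\big|\nu^k(B)-|W_0|\rho_{\theta,\zeta}(B)\big|\le Ce^{-ck}\|B\|_{\rm Lip}$.*

*Proof.* (a) The atoms with prescribed last $N$ symbols have mass at most $\lambda^{-N}Z(\mu_{k-N})\le C\lambda^{-N}$. Consider the binary tree of the last $N$ symbols of elements of $E$. By (G1), each path has at most $l_0+N/2+1$ branchings. So there are at most $2^{l_0+N/2+1}$ leaves.

(b) By (12), two atoms in the interval have $|u|\le\delta(\Lambda/b)^l$. Apply (a) with $l_0=1$ and $N=\min(k,\lfloor c\log(1/\delta)\rfloor)$.

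(c) Fix $j$. By the calculation giving (12), the atoms with $|x_{-j}|<\delta$ lie in at most $2^j$ intervals of length $2\delta$. Their mass is therefore at most $C2^j(\delta^c+\vartheta^k)$.

It is also at most $C(\vartheta^j+\delta)$, by (3) applied to the restriction of $\mu_{k-j}$ to $|x|<\delta$. The smaller of the two bounds is at most $C(\delta^{c}+e^{-ck})$, with a smaller $c$. The second argument also handles the condition at $\partial I_0$. Sum over $j$.

(d) Let $\|B\|_{\rm Lip}\le1$. Let $\phi$ be a Lipschitz probability density supported in $[-2,2]$, and put $\phi_\delta(x)=\delta^{-1}\phi((x-\zeta)/\delta)$. By (c), moving $\zeta$ by at most $2\delta$ changes $\nu^k(B)$ by $O(k\delta^c+ke^{-ck})$. The integral of the approximate slices over $\zeta$ is $\mu_k$. So Lemma 2 gives
$$\nu^k(B)=|W_0|\,\rho_\theta(B\phi_\delta)+O_\phi(k\delta^c+k\delta^{-2}e^{-ck}).$$
For small fixed $\varepsilon$, the error is exponentially small throughout $e^{-2\varepsilon k}\le\delta\le e^{-\varepsilon k}$. Comparing consecutive $k$ shows that $\nu^k(B)$ converges exponentially. Its limit is $|W_0|\lim_{\delta\to0}\rho_\theta(B\phi_\delta)$ for every $\phi$. To identify this with the slice, take $B\ge0$ and approximate $\frac12 1_{[-1,1]}$ from above and below. ∎

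## 3. One orbit along a parameter curve

An *arc* is a holomorphic map $\gamma:\{|t|<t_0\}\to\mathcal U$, considered on a short interval $[0,r]$ that it maps into $Q_0$. Fix $t_0$ so small that horizontal unit-speed lines, and Hamiltonian orbits of all $K\in\mathcal K$, give such holomorphic maps when started in $Q_0$.

For a past $\omega$ admissible at $\theta$, write $p_j(\theta)=f_\theta^jp_\omega$, with first coordinate $x_j(\theta)$. Let $K_\theta$ be the matching function formed from $\omega$ and the infinite future itinerary of this orbit, assigning $+$ to zero. Thus $K_\theta(\theta)=0$.

If $\omega$ is admissible along an arc, put
$$\psi_t(s)=K_{\gamma(t)}(\gamma(s)).$$
The symbols are frozen at $t$, and primes denote derivatives in $s$.

**Lemma 5.** *For every $M$ there are $c>0$ and sets $\Theta_r\subset Q_0$ with $|\Theta_r|\le r^c$ such that the following holds for small $r$. For every arc and every past admissible along it,*
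$$\Big|\Big\{t\in[0,r]:\gamma(t)\notin\Theta_r,\ \sup_{[0,r]}|\psi_t|\ge r^M,\ |\psi_t'(t)|\le r^M\Big\}\Big|\le r^{1+c}.$$

*Proof.* Call a time $j$ *close* if $|x_j|<r^{1/4}$. Let $L_0$ be a large integer depending on $M$. Let $\Theta_r$ consist of the parameters for which some orbit in $\Delta$ has three close times among $L_0$ consecutive times.

Replace these three values of $x$ by zero in the two boundary value problems between them. This shows that $|K(\theta)|\le Cr^{1/4}$ for one of finitely many matching functions. Lemma 3(c) gives $|\Theta_r|\le r^c$.

Put $L=\lceil7M\log(1/r)\rceil$. Classify the points of the set in the lemma by their close times in $[1,L]$ and their symbols at those times. If $L_0$ is large, the number of classes is at most
$$(2L_0+1)^{2\lceil L/L_0\rceil}\le r^{-1/(4M)}.$$

Fix $t$ in one class and put $S=\sup_{[0,r]}|\psi_t'|$. Since $\psi_t(t)=0$, we have $|\psi_t|\le rS$ on $[0,r]$, and $S\ge r^{M-1}$. We claim that every $s$ in the same class satisfies
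$$|\psi_t'(s)|\le r^{1/2}S. \tag{13}$$

If the two itineraries agree up to time $L$, then (11) gives $|\psi'_t(s)|\le|\psi_s'(s)|+r^M\le2rS$.

Otherwise they first differ at a time $j\le L$ that is close for neither. The function $w$ in (10) then satisfies $|w|\ge2r^{1/4}-Cr\ge r^{1/4}$ along the arc. By (7), the logarithmic derivative of $\psi_t-\psi_s=-(w/D_+)\circ\gamma$ is $O(r^{-1/4})$. Since $\psi_s(s)=0$,
$$|\psi_t'(s)|\le r^M+Cr^{-1/4}|\psi_t(s)|\le Cr^{3/4}S.$$

This proves (13). By Lemma 3(b), applied to $\psi'_t$, each class has measure at most $C_Mr^{1+1/(2M)}$. Sum over the classes. ∎

By (9) with $h=0$ and Lemma 3(c), for each $\omega$ and $j\ge1$,
$$|\{\theta\in Q_0:\omega\text{ admissible},\ |x_j(\theta)|<\delta\}|\le C2^j\delta^c. \tag{14}$$
Put $j_0=\lceil7\log(1/\delta)\rceil$, so that $j_0\lambda^{-j_0}\le\delta^2$ for small $\delta$. Let $B_\omega(\delta)$ be the set of admissible parameters with $|x_j|<\delta^{C'}$ for some $1\le j\le j_0$. Fix $C'$ so large that (14) gives $|B_\omega(\delta)|\le C\delta$.

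Call a point $t$ of an arc *$\delta$-good* if $|\psi'_t(t)|\ge\delta$ and $\gamma(t)\notin B_\omega(\delta)$.

**Lemma 6.** *There is $C_2$ such that the following holds for small $\delta$. Let $\omega$ be admissible along an arc, and let $I\subset[0,r]$ be an interval of length $\delta^{C_2}$ containing a $\delta$-good point.*

*(a) The functions $(x_j\circ\gamma)_{j>j_0}$ form a chain on $I$ with $Z_0\le1$.*

*(b) If $n\ge C\log(1/\delta)$ and $\theta\in\gamma(I)$, then*
$$\Big|\frac1{|I|}\int_IA(p_n(\gamma(t)))\,dt-\rho_\theta(A)\Big|\le C\delta^c\|A\|_{\rm Lip}.$$

*Proof.* (a) Let $t_*$ be the good point and $v=\psi'_{t_*}(t_*)$. Choose $C_2\ge2$ so large that the first $j_0$ future symbols are constant on $I$.

For $j\ge j_0$, differentiate (9) at $t$, with $h=x_{j+1}(\gamma(t))$. By (11),
$$(x_{j+1}\circ\gamma)'(t)=D_{\sigma_1\dots\sigma_j}(\gamma(t))\,(v+O(\delta^2)).$$
So $x_{j+1}\circ\gamma$ is monotone on each interval $J$ where these symbols are constant, and $|J|\le8\lambda^{-j}/\delta$. Thus $j|J|\le C\delta$. By (7), the derivative is constant on $J$ up to a factor $1+O(\delta)$. Take $\Lambda_J=|v|\inf_J|D_{\sigma_1\dots\sigma_j}\circ\gamma|$. In particular, $Z_0\le\lambda^{-j_0}/\delta\le1$.

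(b) Put $n_1=\lfloor c'\log(1/\delta)\rfloor$ with $c'$ small, and $n'=n-n_1$. At time $n'$ the chain has $Z\le C|I|$. The partition intervals $J$ on which $x_{n'}$ varies by less than $\delta$ therefore have total length at most $C\delta|I|$. Discard them.

On each remaining $J$, the point $p_{n'}$ lies on an image of the line $x=\zeta$. This image has slope at most $b/\lambda$, and by (6) its coefficients vary by $O(|I|)$. The triangle $\Delta_{\gamma(t)}$ also varies by $O(|I|)$. Move the endpoints of the curve by $O(|I|)$ into $\Delta_\theta$ and join them. This changes the slope by $O(\delta)$, so it gives a u-segment $W_J$ for $f_\theta$.

Parametrized affinely by $J$, this segment stays within $C\delta$ of $p_{n'}\circ\gamma$. Replacing the curve by $W_J$, and the last $n_1$ maps by $f_\theta$, costs at most $C^{n_1}\delta\le\delta^{1/2}$. Lemma 2 bounds the remaining error by
$$Ce^{-cn_1}\sum_J\frac{|J|}{|I|\,|W_J|}\le Ce^{-cn_1}\frac{Z}{|I|}\le C\delta^c,$$
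where we have normalized $\|A\|_{\rm Lip}=1$. ∎

**Lemma 7.** *Let $\omega$ be admissible throughout a square $Q\subset Q_0$. With constants independent of $Q$ and $\omega$:*

*(a) $|\{\theta\in Q:|\partial_aK_\theta(\theta)|<\delta\}|\le C\delta^c$, where the derivative is taken with frozen symbols.*

*(b) $|\{\theta\in Q:|x_j(\theta)|<\delta\}|\le C\delta^c$ for every $j\ge1$.*

*(c) For every $\varepsilon\in(0,1)$ there is $\eta>0$ such that*
$$\big|\{\theta\in Q:\#\{1\le j\le T:|x_j(\theta)|<\eta\}\ge\varepsilon T\}\big|\le Ce^{-cT}.$$

*Proof.* For (a), cut the horizontal sections of $Q$ into intervals of length $r=\delta^{1/M_0}$. The leftovers have area $O(r)$. Apply Lemma 3(c) and Lemma 5.

Next cut the sections into intervals of length $\delta_1^{C_2}$. By (a), the leftovers and the intervals without a $\delta_1$-good point have area at most $C\delta_1^c$. On the other intervals, Lemma 6(a) applies.

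Take $\delta_1=e^{-c'j}$ with $c'$ small. Lemma 1(a) bounds the area in (b) by $C(\delta+e^{-cj})$. The minimum of this bound and (14) proves (b).

For (c), take $\delta_1=e^{-c'T}$ with $c'$ small in terms of $\varepsilon$. Discard the first $j_0\le\varepsilon T/2$ times and apply Lemma 1(b) with $\varepsilon/2$. ∎

## 4. Few itineraries persist along any curve

Use the coordinates $(a,z)$, where $z=b/a^2$, and put
$$\chi(z)=\tfrac12\big(1+\sqrt{1-4z}\big).$$
Let $\mathcal G$ be the set of real power series whose coefficients are dominated in modulus by those of $-\log\chi$. It is a compact, convex, symmetric set of holomorphic functions on $|z|<1/4$. Each $g\in\mathcal G$ satisfies $|g|\le\log2$, and $|g'|\le-(\log\chi)'$ on $(0,1/4)$.

Successive ratios of the homogeneous solution defining $D_\sigma$ have the form $-a\sigma_l\tau_l$. The first $\tau_l$ equals $1$, and
$$\tau_l=1+\sigma_l\sigma_{l-1}z/\tau_{l-1}.$$
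Since $\chi=1-z/\chi$, induction shows that $1-\chi$ dominates $1-\tau_l$ coefficientwise. Hence
$$D_\sigma=\pm a^{|\sigma|}\prod_l\tau_l(z),\qquad\log\tau_l\in\mathcal G. \tag{15}$$

**Lemma 8.** *Let $0<q\le1/2$ and $g\in\mathcal G$. No $K\in\mathcal K$ vanishes to infinite order at a point of $Q_0$ along the level curve of*
$$\xi=\log a+q\log z+g(z)$$
*through that point.*

*Proof.* The level curve is $a={\rm const}\cdot z^{-q}e^{-g(z)}$. The roots of $t^2-at+b$ are $a\chi$ and $az/\chi$. The condition $a>1+b$ says exactly that $1$ lies between them. Along the curve,
$$\frac d{dz}\log(a\chi)=-\frac qz-g'+(\log\chi)'<0,\qquad \frac d{dz}\log\frac{az}\chi=\frac{1-q}z-g'-(\log\chi)'>0.$$
As $z$ decreases to $0$, the larger root increases and the smaller root decreases. So the curve stays in $\Omega$.

By analytic continuation, $K$ would vanish on this whole curve. But $a\asymp z^{-q}\to\infty$, while $b\asymp z^{1-2q}$ stays bounded. This contradicts (K). ∎

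**Lemma 9.** *For every $\eta>0$ there is $M$ with the following property. Let $\Gamma\subset Q_0$ be connected, with diameter $0<\varrho\le1/M$, and let $\theta\in\Gamma$. Take two atoms of $\nu^k$ at $\theta$ whose pasts first differ at $-l$ and whose futures first differ at $j$. Suppose*
$$M\le l\le2\log(1/\varrho),\qquad|u(\theta)|\ge\eta,\qquad|w(\theta)|\ge\eta.$$
*Then their matching functions $K,K'$ cannot both be bounded in modulus by $\varrho^M$ on $\Gamma$.*

*Proof.* Suppose there are counterexamples with $M\to\infty$. By (10) and (12),
$$K-K'=\frac w{D_+}(F-1),\qquad F=\pm\frac{b^lD_+u}{D_-w}.$$
Both matching functions vanish at $\theta$, so $F(\theta)=1$. Now $\eta\le|u(\theta)|,|w(\theta)|\le4$ and $b\Lambda<\lambda$. By (7), for large $l$ we get $l\le j\le C_3l$, with $C_3$ independent of $M$.

On a complex ball of fixed radius $c\eta$ about $\theta$, both $|u|$ and $|w|$ are at least $\eta/2$. By (15), on this ball,
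$$F=e^{(j+l)(\tilde\xi-\tilde\xi(\theta))},\qquad\tilde\xi=\log a+q\log z+g(z)+O(1/l).$$
Here $g\in\mathcal G$, the error term is holomorphic and real at real points, and
$$q=\frac l{j+l}\in\Big[\frac1{1+C_3},\frac12\Big].$$

On $\Gamma$ we have $|F-1|\le C\Lambda^j\varrho^M\le\varrho^{M-C}$. Therefore $|\tilde\xi-\tilde\xi(\theta)|\le\varrho^{M-C}$ there.

Since $\partial_a\tilde\xi=1/a+O(1/l)$, the level set of $\tilde\xi$ through $\theta$ is a holomorphic graph $a=\phi(z)$ over a disc of fixed radius. The set $\Gamma$ lies within $\varrho^{M-C}$ of this graph. Its $z$-projection is thus an interval of length comparable to $\varrho$, containing $z(\theta)$. On that interval, $|K(\phi(z),z)|\le\varrho^{M-C}$.

By Lemma 3(a), each fixed derivative of $z\mapsto K(\phi(z),z)$ at $z(\theta)$ tends to zero as $M\to\infty$. Pass to a subsequence along which $\theta,K,q,g$ converge. The graphs converge to a level curve as in Lemma 8, along which the limit of $K$ vanishes to infinite order. This is a contradiction. ∎

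**Proposition 10.** *There are an integer $C_4$ and $\varepsilon\in(0,1)$ such that, for every $\eta\in(0,\eta_0]$, the following holds with $M$ from Lemma 9. Let $\Gamma,\varrho,\theta$ be as in that lemma, let $N\le\min(k,2\log(1/\varrho))$, and put $T=C_4N$. Then the atoms of $\nu^k$ at $\theta$ that satisfy*
$$\sup_\Gamma|K_\theta|\le\varrho^M,\qquad\#\{1\le j\le T:|x_j|<\eta\}<\varepsilon T$$
*have total mass at most $C\vartheta^{N/2}$.*

*Proof.* Suppose two atoms have pasts first differing at $-l$, with $l\le N$ and $|u|>\eta_0$. By (12), $|x_1-x_1'|\ge\eta_0(b/\Lambda)^N$. By (10), their futures first differ at some $j\le C_4N$, for a suitable $C_4$.

Classify the atoms in the statement by the times $j\le T$ with $|x_j|<\eta$ and their symbols at those times. For small $\varepsilon$, the number of classes is at most
$$\sum_{i<\varepsilon T}\binom Ti2^i\le C\vartheta^{-N/2}.$$

If the two atoms above lie in the same class, then $|w|\ge\eta$ at their first disagreement. Lemma 9 forces $l<M$. So Lemma 4(a) applies to each class with $l_0=M$, and bounds its mass by $C\vartheta^N$. ∎

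## 5. Proof of Theorem B

Put $\nu^\infty=|W_0|\rho_{\theta,\zeta}$ and
$$\Phi_n^k(\theta)=\sup\big\{|\nu^k(B\cdot(A\circ f_\theta^n-\rho_\theta(A)))|:\ \|A\|_{\rm Lip},\|B\|_{\rm Lip}\le1\big\}.$$

**Proposition 11.** *For every $\varepsilon_0>0$ there are $C,c>0$ such that*
$$\int_{Q_0}\Phi_n^k\,d\theta\le Ce^{-cn}\qquad(\varepsilon_0n\le k\le\infty).$$

Theorem B follows, because $\sum_ne^{cn/2}\Phi_n^\infty$ is then integrable, and hence finite almost everywhere.

*Proof.* Lemma 4(d) gives $|\Phi_n^k-\Phi_n^\infty|\le C^ne^{-ck}$. So we may assume that $k\le n^2$ and that $n$ is large. For now, fix $A,B$ of Lipschitz norm at most one, and put
$$\varphi_\omega(\theta)=A(f_\theta^np_\omega)-\rho_\theta(A).$$

Choose the constants in the following order. Take $C_4,\varepsilon$ from Proposition 10, then $\eta\le\eta_0$ from Lemma 7(c), and then $M$ from Lemma 9. Set
$$N=\lfloor\varepsilon_1n\rfloor,\qquad r=e^{-N},\qquad\delta=r^{2M}.$$
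Here $\varepsilon_1\le\varepsilon_0$ is so small that Lemma 6(b) applies and $n\lambda^{-n}\le r$.

Let $Q\subset Q_0$ be any square, and let $\mathcal W$ be a set of pasts admissible throughout $Q$. Let $e_\omega$ be constants with $|e_\omega|\le2d_\omega(\theta)$ on $Q$, and put $F=\sum_{\mathcal W}e_\omega\varphi_\omega$. Steps 1 and 2 will prove
$$\int_QF^2\,d\theta\le Cr^{c_0}, \tag{16}$$
with $C$ and $c_0>0$ independent of $Q$. The integral is not normalized by $|Q|$.

**Step 1: averages of $F$ along arcs.** Let $E_\omega\subset Q$ be the union, within $Q$, of three sets:

* $B_\omega(\delta)$;
* the set $\Theta_r$ of Lemma 5, for the exponent $2M$;
* the exceptional set of Lemma 7(c), for $T=C_4N$.

Then $H=\sum|e_\omega|1_{E_\omega}$ satisfies $H\le C$ and $\int_QH\le Cr^c$. We claim that
$$\Big|\frac1r\int_0^rF\circ\gamma\,dt\Big|\le Cr^c+\frac Cr\int_0^rH\circ\gamma\,dt \tag{17}$$
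for every arc whose image $\Gamma=\gamma([0,r])$ lies in $Q$ and has diameter $\varrho\ge r^2$.

Cut $[0,r]$ into intervals of length $\delta^{C_2}$, leaving a remainder of length at most $r^2$. By Lemmas 6(b) and 2, $\varphi_\omega$ has average $O(\delta^c)$ on every interval containing a point that is $\delta$-good for $\omega$. It remains to bound the weighted measure of the pairs $(\omega,t)$ that are not good.

Pairs with $\gamma(t)\in E_\omega$ give the last term of (17). For each $\omega$, Lemma 5 shows that the other points $t$ that are not good, outside a set of measure $r^{1+c}$, satisfy
$$\sup_\Gamma|K_{\gamma(t)}|<r^{2M}\le\varrho^M.$$
For each fixed $t$, Proposition 10 bounds the total weight of these remaining pasts by $C\vartheta^{N/2}$. The proposition applies because $N\le k$ and $\varrho\le Cr$. This proves (17).

**Step 2: arcs on which one orbit is almost constant.** Fix $\omega\in\mathcal W$. Let $G$ be the set of $\theta\in Q$ for which
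$$\operatorname{dist}(\theta,\partial Q)\ge r^{1/2},\qquad\min_{1\le j\le n}|x_j(\theta)|\ge r^{1/2},\qquad|\partial_aK_\theta(\theta)|\ge r^{1/2}.$$
By Lemma 7, $|Q\setminus G|\le Cr^c$.

For $\theta\in G$, let $K$ be the matching function with past $\omega$, future $\sigma=(\sigma_1,\dots,\sigma_n)$ and end value $h=x_{n+1}(\theta)$. Let $\gamma_\theta$ solve
$$\gamma'=\nabla^\perp K(\gamma),\qquad\gamma(0)=\theta,$$
where $\nabla^\perp=(-\partial_b,\partial_a)$. By (11), its initial speed is at least $r^{1/2}/2$. So $\gamma_\theta([0,r])$ lies in $Q$ and has diameter at least $r^2$.

Along this arc $K=0$, and all entries of the solution of (6) move by $O(r)$. Their signs do not change, so they remain the actual orbit of $p_\omega$. Consequently $\varphi_\omega$ varies by $O(r^c)$ along the arc.

By (9), $\gamma_\theta$ is an integral curve of the vector field $D_\sigma^{-1}\nabla^\perp x_{n+1}$, on the open set of parameters with itinerary $\sigma$. This field preserves the measure $|D_\sigma|\,d\theta$. The open sets for different $\sigma$ are disjoint. Therefore, for each $t\in[0,r]$, the map $\theta\mapsto\gamma_\theta(t)$ is injective on $G$, and by (7) its Jacobian is $1+O(nr)$.

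It follows that, for every bounded $\Psi$,
$$\int_Q\Psi\,d\theta=\int_G\frac1r\int_0^r\Psi(\gamma_\theta(t))\,dt\,d\theta+O(r^c\|\Psi\|_\infty).$$
Apply this to $\Psi=\varphi_\omega F$, use (17), and then apply it to $\Psi=H$. We obtain
$$\Big|\int_Q\varphi_\omega F\,d\theta\Big|\le Cr^{c_0}.$$
Summing with the weights $|e_\omega|$ proves (16).

**Step 3: freezing the weights.** Divide $Q_0$ into squares of side comparable to $r_0=r^{c_0/4}$. In each square, let $\mathcal W$ consist of the pasts that are $Cr_0$-robust at the centre. Let $e_\omega$ be the value of $d_\omega B(p_\omega)$ there.

These pasts are admissible throughout the square. Their weights vary by a factor $1+O(kr_0)$, and their atoms move by $O(r_0)$. A past that is $2Cr_0$-robust anywhere in the square belongs to $\mathcal W$. So Lemma 4(c) gives
$$\nu^k(B\cdot(A\circ f_\theta^n-\rho_\theta(A)))=F(\theta)+O(kr_0^c+ke^{-ck}).$$
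There are $O(r^{-c_0/2})$ squares. By (16), the left side has $L^2(Q_0)$ norm at most $Ce^{-cn}$.

**Step 4: uniformity in the observables.** Take a partition of unity on $[-2,2]^2$ with mesh $s$, consisting of $O(s^{-2})$ functions of Lipschitz norm $O(s^{-1})$. Every $A$ or $B$ of norm at most one is uniformly within $O(s)$ of a combination of these functions with coefficients in $[-1,1]$. By bilinearity,
$$\int_{Q_0}\Phi_n^k\,d\theta\le Cs+Cs^{-6}e^{-cn}.$$
Take $s=e^{-cn/7}$. ∎

## 6. Proof of Theorem A

From now on $\zeta=0$. For $k\ge1$, put
$$\kappa_n^k=\int\nabla(A\circ f^n)\cdot X\,d\mu_k.$$
Let $S_n^k(\theta)$ be the supremum of $|\kappa_n^k|$ over $\|A\|_{C^1},\|X\|\le1$. The next lemma is a finite-time version of Wormell's reduction in [W2].

**Lemma 12.** *We have $S_n^k\le C$. For integers $1\le J\le c\min(n,k)$,*
$$S_n^k\le Ce^{-cJ}+C^J\sum_{|l|\le J}\Phi_{n+l}^{k-l}.$$

*Proof.* Subtract a constant so that $\rho_\theta(A)=0$. Let $s$ denote the slope of the piece under consideration, and write $\partial_u=\partial_x+s\partial_y$. We have
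$$X\cdot\nabla=X^1\partial_u+(X^2-sX^1)\partial_y,\qquad\partial_y(\Psi\circ f)=(\partial_u\Psi-s\partial_y\Psi)\circ f.$$
Define functions $U_j,V_j$ on the pieces of $\mu_{k+j}$ by
$$U_0=X^1,\quad V_0=X^2-sX^1,\quad U_{j+1}=V_j\circ f^{-1},\quad V_{j+1}=-sU_{j+1}.$$
Iterating the two identities gives
$$\kappa_n^k=\sum_{j=0}^n\int U_j\,\partial_u(A\circ f^{n-j})\,d\mu_{k+j}+\int V_n\,\partial_yA\,d\mu_{k+n}.$$
Each piece of $\mu_k$ lies in one half-plane $\pm y\ge0$, and $f^{-1}$ contracts pieces affinely. Thus $U_j$ and $V_j$ have $C^2$ norm at most $Cs_0^j$ on each piece. In particular, the last integral is $O(s_0^n)$.

Integrate by parts on each piece. By (3), the $j$-th term is $O(s_0^j)$, which proves $S_n^k\le C$. By Lemma 2, the interior terms have total size at most
$$C\sum_js_0^je^{-c(n-j)}\le Ce^{-c'n}.$$
The boundary terms at the images of the two ends of $W_0$ total $O(\lambda^{-k})$.

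Every other endpoint of a piece of $\mu_{k+j}$ was created by a cut. It equals $f^ip$, where $i\ge1$ and $p$ is an atom of $\nu^{k+j-i}$. Each such atom contributes two endpoints. The remaining boundary terms are therefore
$$\sum_{j=0}^n\sum_{i=1}^{k+j}\nu^{k+j-i}\big(w_{ij}\cdot A\circ f^{n-j+i}\big),\qquad|w_{ij}|\le Cs_0^j\lambda^{-i}. \tag{18}$$
Here $w_{ij}(p)$ is the sum, over the two adjacent pieces, of $\pm U_j(f^ip)$ divided by the stretching factor over the last $i$ steps. Terms with $i>J$ or $j>J$ total $O(e^{-cJ})$.

For $i,j\le J$, we approximate $w_{ij}$ by a Lipschitz function. Extend $X$ to a bounded Lipschitz field on $\mathbb R^2$. Recompute all slopes appearing in $w_{ij}$ by starting (2) with slope zero at time $-2J$, where $p$ is at time $0$. Only slopes at times at least $-J$ appear, so this changes $w_{ij}$ by $O(2^{-J})$.

The new function is $X(f^{i-j}p)$ paired with a bounded covector that depends only on the symbols at times $1\le|m|\le2J$. Mark the points of $\mathcal S$ where one of these $x_m$ vanishes. On $\mathcal S$, each $x_m$ is piecewise affine, with at most $2^{|m|}$ pieces and nonzero slopes by (7) and the calculations giving (10) and (12). So there are at most $C^J$ marked points, and the function is $C^J$-Lipschitz between them.

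Multiply it by $\min(1,d/\delta)$, where $d$ is the distance to the marked points. By Lemma 4(b), the resulting error in $L^1(\nu^{k+j-i})$ is at most $C^J(\delta^c+\vartheta^{k-J})$. This is $O(2^{-J})$ if $\delta=C'^{-J}$ with $C'$ large and $J\le ck$.

The approximation has Lipschitz norm at most $C^J$. Substituting it into (18) proves the lemma. ∎

Take $J$ to be a small multiple of $n$. Proposition 11 and the bound $S_n^k\le C$ give, for every $\varepsilon_0>0$ and $1\le p<\infty$,
$$\|S_n^k\|_{L^p(Q_0)}\le Ce^{-cn/p}\qquad(k\ge\varepsilon_0n). \tag{19}$$

**Proof of part 1.** The measures $\mu_k$ converge weakly to $|W_0|\rho_\theta$. By (3), $\rho_\theta\{|x|<\delta\}\le C\delta$. So $\bigcup_{j<n}f^{-j}\mathcal S$ is a null set, and off this set the bounded function $\nabla(A\circ f^n)\cdot X$ is continuous. Hence
$$\kappa_n^k\to|W_0|\kappa_n\qquad(k\to\infty). \tag{20}$$
Let $S_n$ be the supremum of $|\kappa_n|$ over $\|A\|_{C^1},\|X\|\le1$. Fix one segment $W_0$. Fatou's lemma and (19) give
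$$\|S_n\|_{L^p(Q_0)}\le Ce^{-cn/p}. \tag{21}$$
Thus $\sum_ne^{cn/2}S_n$ is finite almost everywhere, which is part 1.

**Proof of part 3.** Fix $A\in C^1$. Let $g$ be a smooth probability density supported in $U$ that is a product of two unimodal bump functions. Put
$$R^N(\theta)=\int A\circ f_\theta^N\;g\,dx\,dy,\qquad g_k=b^{-k}g\circ f_\theta^{-k}.$$
By Lemma 2, $R^N\to R_A$ uniformly on $Q_0$. Each $R^N$ is Lipschitz, and the chain rule gives
$$\partial_vR^N=\sum_{n=0}^{N-1}\hat\kappa_n^{N-n},\qquad\hat\kappa_n^k=\int\nabla(A\circ f^n)\cdot X_v\;g_k\,dx\,dy.$$

We first treat small $k$. The field $g_kX_v$ is Lipschitz and supported in $\Delta$, so
$$\hat\kappa_n^k=-\int(A\circ f^n-\rho_\theta(A))\operatorname{div}(g_kX_v)\,dx\,dy.$$
On almost every horizontal line, the divergence is smooth on at most $2^k$ intervals and has $BV$ norm at most $C^k$. Lemma 2 gives $|\hat\kappa_n^k|\le C^ke^{-cn}$. Fix $\varepsilon_0$ so small that this is at most $Ce^{-cn/2}$ for $k\le\varepsilon_0n$.

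For larger $k$, note that $g\,dx\,dy$ is the integral, with respect to $dy\,dt$, of the horizontal segments $\{x:g(x,y)>t\}\times\{y\}$. Since (19) is uniform in $W_0$, it also bounds $\hat\kappa_n^k$ for $k\ge\varepsilon_0n$. Altogether,
$$\|\hat\kappa_n^k\|_{L^p(Q_0)}\le Ce^{-cn/p}\qquad\text{for all }k\ge1.$$

By (20) and bounded convergence, $\hat\kappa_n^k\to\kappa_n$ in $L^p$ for each fixed $n$. Dominated convergence for series now gives
$$\partial_vR^N\longrightarrow\sum_n\kappa_n(\,\cdot\,;A,X_v)\quad\text{in }L^p(Q_0).$$
So $R_A$ lies in $W^{1,p}$ on the interior of $Q_0$, and (1) is its weak derivative.

**Proof of part 2.** A continuous function in $W^{1,3}$ on a planar domain is differentiable almost everywhere, with derivative equal to its weak gradient [EG, §6.2]. Thus part 2 holds almost everywhere, simultaneously for a countable dense set of $A\in C^1$.

By (21), $G=\sum_nS_n$ lies in $L^3(Q_0)$, and $|\nabla R_A|\le C\|A\|_{C^1}G$. Morrey's inequality gives
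$$\frac{|R_A(\theta+h)-R_A(\theta)|}{|h|}\le C\|A\|_{C^1}\Big(|h|^{-2}\int_{B(\theta,2|h|)}G^3\Big)^{1/3}.$$
Suppose $\theta$ is an interior Lebesgue point of $G^3$ with $G(\theta)<\infty$. Then both the difference quotients and the series (1) are bounded by $C_\theta\|A\|_{C^1}$. Differentiability and formula (1) therefore extend from the dense set to every $A\in C^1$.

Covering $\mathcal M$ by the interiors of countably many squares $Q_0$ completes the proof of Theorem A. ∎
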